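\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spn}{span}

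\begin{document}

\title[Matrix weights and truncated Toeplitz operators]{Testing conditions for the Hilbert transform with two matrix weights and for truncated Toeplitz operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ and $w$ be measures on the real line that take values in the positive semidefinite $d\times d$ matrices and have no common point masses. We prove that the Hilbert transform satisfies
\[
\|H(\sigma f)\|_{L^2(w)}\le C\|f\|_{L^2(\sigma)}
\]
if and only if the Poisson $A_2$ condition and two testing conditions on intervals hold. This settles the matrix version of the Nazarov--Treil--Volberg conjecture. We also characterize the bounded truncated Toeplitz operators on an arbitrary model space. We show that the reproducing kernel thesis fails for these operators, which answers a question of Baranov, Chalendar, Fricain, Mashreghi and Timotin.
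\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Hilbert transform and testing conditions}

A \emph{matrix weight} is a locally finite Borel measure $\sigma$ on $\Rbb$ whose values are positive semidefinite $d\times d$ matrices. The space $L^2(\sigma)$ consists of the $\Cbb^d$-valued functions $f$ with
\[
\|f\|_\sigma^2=\int\ip{d\sigma(t)f(t)}{f(t)}<\infty,
\]
modulo those of zero norm. The two weight problem asks for which pairs $\sigma,w$ one has
\begin{equation}\label{e_two}
\|H(\sigma f)\|_w\le C\|f\|_\sigma,\qquad H(\sigma f)(x)=\int\frac{d\sigma(t)f(t)}{x-t},
\end{equation}
uniformly over the regularizations of the singular integral.

For a scalar density and its reciprocal, the answer is the $A_2$ condition of R.~Hunt, B.~Muckenhoupt and R.~Wheeden \cite{HMW}. For two scalar measures, M.~Cotlar and C.~Sadosky \cite{CS} found a criterion that involves an unknown analytic function. F.~Nazarov, S.~Treil and A.~Volberg conjectured (see \cite{Vo}) that it suffices to verify a Poisson $A_2$ condition and to test \eqref{e_two} and its dual on indicators of intervals. This was proved in two papers, by M.~Lacey, E.~Sawyer, C.-Y.~Shen and I.~Uriarte-Tuero \cite{LSSU} and by M.~Lacey \cite{La}. T.~Hyt\"onen \cite{Hy} later allowed common point masses.

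Less is known for $d\ge2$. The one weight problem was solved by S.~Treil and A.~Volberg \cite{TV}. For two weights, the $A_2$ condition is necessary \cite{LT2}, and certain bump conditions are sufficient \cite{CIM}. K.~Bickel, A.~Culiuc, S.~Treil and B.~Wick \cite{BCTW} proved a testing theorem for dyadic model operators. To our knowledge, the problem for the Hilbert transform itself has remained open for every $d\ge2$.

The case $d=2$ is hidden in a scalar problem of operator theory. Let $\Theta$ be a nonconstant inner function in the unit disc $\D$, and let $P_\Theta$ be the orthogonal projection of $L^2(\T)$ onto the model space $K_\Theta=H^2\ominus\Theta H^2$. For $\varphi\in L^2(\T)$, D.~Sarason \cite{Sa} defined the \emph{truncated Toeplitz operator}
\[
A_\varphi f=P_\Theta(\varphi f),\qquad f\in K_\Theta^\infty:=K_\Theta\cap H^\infty.
\]
A.~Baranov, I.~Chalendar, E.~Fricain, J.~Mashreghi and D.~Timotin \cite{BCFMT} showed that such an operator may be bounded without having a bounded symbol. They also asked whether $A_\varphi$ must be bounded when it is bounded on the normalized reproducing kernels and on their conjugates. Boundedness criteria are known for the Paley--Wiener space \cite{Ro}, for one-component inner functions \cite{BBK,Be}, and for positive symbols \cite{LSSUW}. We know of no testing criterion that covers all $\Theta$ and $\varphi$.

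\subsection{New results and organization of the paper}

One step of our argument resembles a device that E.~Doubtsov, A.~Tselishchev and I.~Vasilyev \cite[Lemmas 3.1 and 3.2]{DTV} applied to reverse Carleson measures. Multiplication by $z^N$ preserves every norm carried by the circle, while it moves the spectrum of a function and changes its values inside the disc. It therefore separates the boundary part of an inequality from the interior part. In \cite{DTV}, the interior part disappears as $N\to\infty$. For the Hilbert transform, the same multiplication leaves a remainder of finite rank. We keep these remainders and sum them over $N$. The sum is expressed through Cauchy integrals at one interior point, and it can be differentiated explicitly (Lemma~\ref{l_main}).

In Section~\ref{s_shift}, we use this identity to prove a general testing theorem. An operator that commutes with the shift up to rank $d$ has norm at most $20d$ times the constant obtained by testing it and its adjoint on Cauchy kernels (Theorem~\ref{t_shift}). The identity is a localized form of Cotlar's identity \cite{Co}, and the use of shift invariance in weighted inequalities goes back to \cite{CS}. We also use Green's formula in the manner of the Bellman function method \cite{NT}, and an extrapolation trick of A.~Culiuc and S.~Treil \cite{CT}.

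In Section~\ref{s_matrix}, we prove the matrix Nazarov--Treil--Volberg conjecture for weights without common point masses (Theorem~\ref{t_matrix}). The scalar theorem of \cite{LSSU,La} is not used, and the proof needs no dyadic grids, stopping times or energy conditions.

Section~\ref{s_tto} treats truncated Toeplitz operators. For a real symbol, it suffices to test $A_\varphi$ on the difference quotients of linear combinations of $\Theta$ and of one more explicit function (Theorem~\ref{t_tto}). This second function cannot be omitted, so the question from \cite{BCFMT} has a negative answer (Theorem~\ref{t_rkt}). The latter fact is a short deduction from an example of Nazarov and Volberg \cite{NV}.

Section~\ref{s_remarks} lists some questions that we leave open.

\subsection*{Notations}
We write $a\lesssim b$ if $a\le Cb$ with an absolute constant $C$. Normalized Lebesgue measure on $\T$ is denoted by $m$. For a matrix $R\ge0$, we put $\ip{x}{y}_R=\ip{Rx}{y}$ and $|x|_R^2=\ip{Rx}{x}$. For functions on $\D$, we put $\cL=\partial\bar\partial$ and $Dy=(\partial y,\bar\partial y)$. Inner products of such pairs are summed over the two components, so that $|Dy|_R^2=|\partial y|_R^2+|\bar\partial y|_R^2$.

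\section{Operators that almost commute with the shift}\label{s_shift}

\subsection{Formulation of the result}

For $j=1,2$, let $U_j$ be a unitary operator on a Hilbert space $\cH_j$. Let $E_j\subset\cH_j$ be a subspace of dimension at most $d$, with orthogonal projection $\pi_j$. We assume that $E_j$ is \emph{cyclic}, that is,
\[
\cP_j=\spn\{U_j^ne:\ n\in\mathbb Z,\ e\in E_j\}
\]
is dense in $\cH_j$. The indices of $U_j$ and $\pi_j$ will be omitted. The reader may think of $U$ as multiplication by $z$ in a weighted space on $\T$, and of $E_j$ as the constants.

Consider linear maps $X:\cP_1\to\cH_2$, $Y:\cP_2\to\cH_1$ and $J:E_1\to E_2$ such that
\begin{equation}\label{e_comm}
\ip{Xf}{g}=\ip{f}{Yg},\qquad Xf-UXU^{-1}f=J\pi f\qquad(f\in\cP_1,\ g\in\cP_2).
\end{equation}
Then $Y-UYU^{-1}=J^*\pi$, so the roles of $X$ and $Y$ are symmetric. Both maps are closable, and we denote their closures by the same letters. Iterating \eqref{e_comm}, we get
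\begin{equation}\label{e_zN}
X-U^NXU^{-N}=\sum_{j=0}^{N-1}U^jJ\pi U^{-j},\qquad N\ge0.
\end{equation}
In particular, $\|XU^ne\|=O(1+|n|)$ for $e\in E_1$. Hence, for $\mu\in\Cbb\setminus\T$, the Neumann series of $(U-\mu)^{-1}e$ converges in the graph norm of $X$.

\begin{theorem}\label{t_shift}
Assume \eqref{e_comm}. Suppose that
\[
\|Xf\|\le\cT\|f\|,\qquad\|Yg\|\le\cT\|g\|
\]
whenever $\mu\in\Cbb\setminus\T$, $f\in(U-\mu)^{-1}E_1$ and $g\in(U-\mu)^{-1}E_2$. Then $X$ is bounded, and $\|X\|\le20\,d\,\cT$.
\end{theorem}

\subsection{Main lemma}

For $\la\in\D$, consider on each $\cH_j$ the Poisson operator
\[
\mathsf P_\la=\sum_{N\ge0}\la^NU^{-N}+\sum_{N\ge1}\bar\la^NU^N.
\]
It is harmonic in $\la$ and defines an inner product $\ip{f}{g}_\la=\ip{\mathsf P_\la f}{g}$, with
\begin{equation}\label{e_norm}
\|f\|_\la^2=(1-|\la|^2)\|(U-\la)^{-1}f\|^2=(1-|\la|^2)\|(1-\bar\la U)^{-1}f\|^2.
\end{equation}
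Put $u(\la)=\pi\mathsf P_\la|_{E_1}$ and $v(\la)=\pi\mathsf P_\la|_{E_2}$. These are positive definite harmonic matrix functions. Let $\E_\la$ be the projection onto $E_j$ that is orthogonal for $\ip{\cdot}{\cdot}_\la$. It equals $u^{-1}\pi\mathsf P_\la$ on $\cH_1$ and $v^{-1}\pi\mathsf P_\la$ on $\cH_2$.

For $f\in\cH_1$, we split $\pi\mathsf P_\la f$ into its analytic and antianalytic parts,
\[
f_+(\la)=\sum_{N\ge0}\la^N\pi U^{-N}f,\qquad f_-(\la)=\sum_{N\ge1}\bar\la^N\pi U^Nf.
\]
We define operators $u_\pm(\la)$ on $E_1$ by $u_\pm(\la)e=e_\pm(\la)$. Finally, put
\[
p(\la)=\E_\la X|_{E_1},\qquad q(\la)=\E_\la Y|_{E_2}.
\]
All these functions are smooth in $\D$.

\begin{lem}\label{l_main}
Let $f\in\cP_1$. Put $a(\la)=\E_\la f$ and $b(\la)=\E_\la Xf$, and define $\kappa(\la)\in E_2$ by
\[
\ip{\kappa(\la)}{e}=\ip{f-a(\la)}{Ye}_\la,\qquad e\in E_2.
\]
Then
\begin{equation}\label{e_main}
Db=(Dp)a+D(v^{-1}\kappa)+\bigl((p+Ju_-)\partial a,\ (p-Ju_+)\bar\partial a\bigr).
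\end{equation}
\end{lem}

\begin{proof}
For $g\in\cP_1$, formula \eqref{e_zN} gives
\begin{align*}
U^{-N}Xg&=XU^{-N}g+\sum_{j=0}^{N-1}U^{j-N}J\pi U^{-j}g,\qquad N\ge0,\\
U^{N}Xg&=XU^{N}g-\sum_{j=0}^{N-1}U^{j}J\pi U^{N-j}g,\qquad N\ge1.
\end{align*}
Multiply the first line by $\la^N$ and the second by $\bar\la^N$. Pair with $e\in E_2$ and sum over $N$. The series converge absolutely, and we obtain
\[
\ip{Xg}{e}_\la=\ip{g}{Ye}_\la+\Bigl\langle\sum_{j\ge1}\la^jU^{-j}Jg_+(\la)-\sum_{j\ge0}\bar\la^jU^jJg_-(\la),\ e\Bigr\rangle.
\]

Now fix $\la$ and take $g=f-a(\la)$. Then $g_+(\la)+g_-(\la)=\pi\mathsf P_\la g=0$, so the last term equals $\ip{Jg_+(\la)}{e}_\la$. This means that $v(b-pa)=\kappa+vJg_+(\la)$. Thus, everywhere in $\D$,
\[
b-pa-v^{-1}\kappa=J(f_+-u_+a)=-J(f_--u_-a).
\]
Apply $\bar\partial$ using the first expression, and $\partial$ using the second. Since $f_+,u_+$ are analytic and $f_-,u_-$ are antianalytic, we get \eqref{e_main}.
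\end{proof}

\subsection{Essential computations}

Let $R$ be a smooth positive definite matrix function, let $x$ be a smooth vector function, and put $y=R^{-1}x$. Along any real direction we have $x'-R'y=Ry'$. Therefore,
\begin{align}
\ip{R^{-1}x}{x}'&=2\re\ip{x'}{y}-\ip{R'y}{y},\label{e_first}\\
\ip{R^{-1}x}{x}''&=2|y'|_R^2+2\re\ip{x''}{y}-\ip{R''y}{y}.\notag
\end{align}
Summing over the two coordinate directions, we get
\begin{equation}\label{e_lap}
\cL\ip{R^{-1}x}{x}=|Dy|_R^2+2\re\ip{\cL x}{y}-\ip{(\cL R)y}{y}.
\end{equation}

Let $G$ be the measure on $\D$ with density $\frac2\pi\log\frac1{|\la|}$. If $\Phi\ge0$ is smooth and $\cL\Phi\le0$, then Green's formula gives
\begin{equation}\label{e_green}
\int_\D(-\cL\Phi)\,dG=\Phi(0)-\lim_{r\to1}\int_\T\Phi(r\zeta)\,dm(\zeta)\le\Phi(0).
\end{equation}

For a vector $h$ in either space, put $V_h(\la)=\|h-\E_\la h\|_\la^2$. We state the next lemma for $\cH_1$. It also holds for $\cH_2$, with $v$ in place of $u$.

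\begin{lem}\label{l_LP}
For $h\in\cH_1$, we have $-\cL V_h=|D\E_\la h|_u^2$ and
\begin{gather}
\lim_{r\to1}\int_\T V_h(r\zeta)\,dm(\zeta)=0,\label{e_pot}\\
\|h\|^2=\|\pi h\|^2+\int_\D|D\E_\la h|_u^2\,dG.\label{e_LP}
\end{gather}
\end{lem}

\begin{proof}
Write $V_h=\|h\|_\la^2-\ip{u^{-1}x}{x}$, where $x=\pi\mathsf P_\la h$. The functions $\|h\|_\la^2$, $u$ and $x$ are harmonic, so the first claim follows from \eqref{e_lap}.

The square root of the integral in \eqref{e_pot} is a seminorm of $h$, and it does not exceed $\|h\|$. By cyclicity, it is enough to consider $h=U^ne$ with $e\in E_1$. By the spectral theorem, the integral is then at most
\[
\int_\T\|(U^n-\zeta^n)e\|_{r\zeta}^2\,dm(\zeta)=2(1-r^{|n|})\|e\|^2.
\]
This proves \eqref{e_pot}. Now \eqref{e_LP} is \eqref{e_green} for $\Phi=V_h$.
\end{proof}

The second lemma is a version of the trick from \cite{CT}. Call a vector-valued rational function \emph{$k$-admissible} if it is a vector polynomial divided by a scalar polynomial of degree at most $k$ with all zeros in $(-\infty,-1]$. For example, if $R$ is a positive definite $d\times d$ matrix and $0\le M\le R$, then $s\mapsto(R+sM)^{-1}x$ is $d$-admissible, with denominator $\det(R+sM)$.

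\begin{lem}\label{l_extra}
Let $\nu$ be a $\sigma$-finite measure, let $k\ge1$, and let $F_t$ be a measurable family of $k$-admissible functions. If
\[
\int|F_t(s)|^2\,d\nu(t)\le\frac Bs\quad\text{for all }s>0,
\]
then $\int|F_t(0)|^2\,d\nu(t)\le(6k)^2B$.
\end{lem}

\begin{proof}
Put $\tau=1/(2k)$. By Tonelli's theorem, it suffices to prove that
\begin{equation}\label{e_extra}
|F(0)|^2\le9\int_\Rbb|F(\tau^2+x^2)|^2\frac{\tau\,dx}{\pi(\tau^2+x^2)}
\end{equation}
for each $k$-admissible $F$. We may assume that the integral is finite, so $F$ is bounded at infinity.

Let $s_j\le-1$ be the zeros of the denominator, counted with multiplicity, and put $\zeta_j=\sqrt{\tau^2-s_j}$. The function
\[
F(\tau^2-\zeta^2)\prod_j\frac{\zeta_j-\zeta}{\zeta_j+\zeta}
\]
is bounded and analytic in the right half-plane. At $\zeta=ix$ its norm is $|F(\tau^2+x^2)|$. Moreover,
\[
\prod_j\frac{\zeta_j+\tau}{\zeta_j-\tau}\le\bigl(\sqrt{1+\tau^2}+\tau\bigr)^{2k}\le\exp(2k\tau)<3.
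\]
The Poisson formula at $\zeta=\tau$ and the Cauchy--Schwarz inequality give \eqref{e_extra}.
\end{proof}

\subsection{Proof of Theorem~\ref{t_shift}}

By homogeneity, we may assume that $\cT=1$. Fix $f\in\cP_1$. We will estimate the three terms on the right-hand side of \eqref{e_main}.

\subsubsection{Step 1: the testing conditions}
Let $e\in E_1$. By \eqref{e_comm},
\[
X(U-\mu)^{-1}e=(U-\mu)^{-1}\bigl(Xe-J\pi U(U-\mu)^{-1}e\bigr).
\]
The vector $\pi U(U-\mu)^{-1}e$ equals $u_+(\la)e$ for $\mu=\la$, and $-u_-(\la)e$ for $\mu=1/\bar\la$. Hence the hypothesis and \eqref{e_norm} give
\begin{equation}\label{e_test}
\|Xe\mp Ju_\pm(\la)e\|_\la\le|e|_{u(\la)},\qquad\la\in\D,
\end{equation}
where $\la=0$ is included by continuity. Since $Ju_\pm e\in E_2$, the Pythagorean theorem turns this into
\begin{equation}\label{e_pyth}
V_{Xe}+|(p\mp Ju_\pm)e|_v^2\le|e|_u^2.
\end{equation}
In particular, the last term of \eqref{e_main} has $v$-norm at most $|Da|_u$. Also, \eqref{e_test} at $\la=0$ gives $\|Xe\|\le\|e\|$. By symmetry, $\|Ye\|\le\|e\|$ for $e\in E_2$, so
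\begin{equation}\label{e_zero}
\|\pi Xf\|\le\|f\|.
\end{equation}

Define matrix functions $M_1$ on $E_1$ and $M_2$ on $E_2$ by $\ip{M_1e}{e}=V_{Xe}$ and $\ip{M_2e}{e}=V_{Ye}$. By \eqref{e_pyth} and its counterpart for $Y$,
\begin{equation}\label{e_M}
0\le M_1\le u,\qquad0\le M_2\le v.
\end{equation}
Note that $\ip{\kappa}{e}=\ip{f-\E_\la f}{Ye-\E_\la Ye}_\la$. Thus Lemma~\ref{l_LP} and polarization give
\begin{equation}\label{e_LM}
\begin{gathered}
-\ip{(\cL M_1)e}{e}=|(Dp)e|_v^2,\qquad-\ip{(\cL M_2)e}{e}=|(Dq)e|_u^2,\\
-\ip{\cL\kappa}{e}=\ip{Da}{(Dq)e}_u.
\end{gathered}
\end{equation}

\subsubsection{Step 2: the term $(Dp)a$}
This step is a harmonic analogue of the embedding theorem in \cite{CT}. Let $x=\pi\mathsf P_\la f$. For $s\ge0$, put
\[
a_s=(u+sM_1)^{-1}x,\qquad\Phi_s=\|f\|_\la^2-\ip{a_s}{x}.
\]
Then $\Phi_s\ge V_f\ge0$ and $\Phi_s(0)\le\|f\|^2$. By \eqref{e_lap} and \eqref{e_LM},
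\[
-\cL\Phi_s=|Da_s|_{u+sM_1}^2+s|(Dp)a_s|_v^2.
\]
Hence \eqref{e_green} gives $\int|(Dp)a_s|_v^2\,dG\le\|f\|^2/s$ for $s>0$. By \eqref{e_M}, the function $s\mapsto v^{1/2}(Dp)a_s$ is $d$-admissible for every $\la$. Since $a_0=a$, Lemma~\ref{l_extra} yields
\begin{equation}\label{e_est1}
\int_\D|(Dp)a|_v^2\,dG\le(6d)^2\|f\|^2.
\end{equation}

\subsubsection{Step 3: the term $D(v^{-1}\kappa)$}
For $s>0$, put
\[
y_s=(v+sM_2)^{-1}\kappa,\qquad\Psi_s=\frac{V_f}s-\ip{y_s}{\kappa}.
\]
Fix $\la$ and let $y=y_s(\la)$. Expanding $V_{f-sYy}$, we see that
\[
\Psi_s(\la)=|y|_v^2+\frac1sV_{f-sYy}(\la)\ge0.
\]
Also, $\Psi_s(0)\le\|f\|^2/s$. By \eqref{e_lap} and \eqref{e_LM},
\begin{align*}
-\cL\Psi_s&=\frac1s|Da|_u^2+|Dy_s|_{v+sM_2}^2-2\re\ip{Da}{(Dq)y_s}_u+s|(Dq)y_s|_u^2\\
&=|Dy_s|_{v+sM_2}^2+\frac1s|Da-s(Dq)y_s|_u^2\ \ge\ |Dy_s|_v^2.
\end{align*}
Hence $\int|Dy_s|_v^2\,dG\le\|f\|^2/s$. By \eqref{e_M}, the function $s\mapsto v^{1/2}Dy_s$ is $2d$-admissible, with denominator $(\det(v+sM_2))^2$. Its value at $s=0$ is $v^{1/2}D(v^{-1}\kappa)$. So Lemma~\ref{l_extra} yields
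\begin{equation}\label{e_est2}
\int_\D|D(v^{-1}\kappa)|_v^2\,dG\le(12d)^2\|f\|^2.
\end{equation}

\subsubsection{Step 4: conclusion}
By \eqref{e_LP}, we have $\int|Da|_u^2\,dG\le\|f\|^2$. Apply \eqref{e_LP} to $Xf$ as well, and use \eqref{e_main}, \eqref{e_zero}, \eqref{e_est1} and \eqref{e_est2}. We get
\[
\|Xf\|\le\|\pi Xf\|+\Bigl(\int_\D|Db|_v^2\,dG\Bigr)^{1/2}\le(1+6d+12d+1)\|f\|\le20d\|f\|.
\]
The theorem is proved.

\section{The Hilbert transform with two matrix weights}\label{s_matrix}

\subsection{Main definitions and formulation of the result}

Let $\sigma$ and $w$ be $d\times d$ matrix weights on $\Rbb$. For $\eps>0$, put
\[
h_\eps(x)=\frac{x}{x^2+\eps^2},\qquad H_\eps(\sigma f)(x)=\int h_\eps(x-t)\,d\sigma(t)f(t).
\]
We consider three constants, each of which may be infinite. The first, $\cN$, is the best constant in
\[
\|H_\eps(\sigma f)\|_w\le\cN\|f\|_\sigma,
\]
taken over all $\eps>0$ and all bounded Borel functions $f$ with compact support. The second, $\cI$, is the best constant in the testing conditions
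\[
\|\one_IH_\eps(\sigma\one_Ie)\|_w\le\cI\,\|\one_Ie\|_\sigma,\qquad
\|\one_IH_\eps(w\one_Ie)\|_\sigma\le\cI\,\|\one_Ie\|_w,
\]
taken over all $\eps>0$, bounded intervals $I$ and vectors $e\in\Cbb^d$. The third is the Poisson $A_2$ characteristic
\[
\cA=\sup_{\im z>0}\bigl\|Pw(z)^{1/2}P\sigma(z)^{1/2}\bigr\|,\qquad P\sigma(z)=\int\frac{\im z}{|t-z|^2}\,d\sigma(t).
\]
The quantity $\|R^{1/2}S^{1/2}\|$ is nondecreasing in each of the matrices $R,S\ge0$. If the Poisson integrals diverge, we define $\cA$ by restricting both weights to $[-n,n]$ and letting $n\to\infty$.

\begin{theorem}\label{t_matrix}
Suppose that $w(\{x\})\sigma(\{x\})=0$ for all $x\in\Rbb$. Then $\cN$ is finite if and only if $\cA$ and $\cI$ are finite. More precisely,
\[
\max(\cA,\cI)\le\cN\lesssim d\,\cI+d^3\cA.
\]
\end{theorem}

Each of the three constants is the supremum over $n$ of its values for the weights restricted to $[-n,n]$. We therefore assume from now on that both weights have compact support. A bounded scalar kernel $k(x,t)$ then defines an operator $f\mapsto\int k(\cdot,t)\,d\sigma(t)f(t)$ from $L^2(\sigma)$ to $L^2(w)$. Its squared Hilbert--Schmidt norm is
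\begin{equation}\label{e_HS}
\iint|k(x,t)|^2\,\tr\bigl(dw(x)\,d\sigma(t)\bigr).
\end{equation}
The scalar measure in \eqref{e_HS} is positive and finite. Under the hypothesis of the theorem, it gives no mass to the diagonal. We write $T_\eps f=H_\eps(\sigma f)$, so that $T_\eps^*g=-H_\eps(wg)$.

\subsection{A Hardy inequality}

\begin{lem}\label{l_Hardy}
Let $\alpha_j,\beta_j$, $1\le j\le n$, be positive semidefinite $d\times d$ matrices such that
\[
\Bigl\|\Bigl(\sum_{k\ge l}\beta_k\Bigr)^{1/2}\Bigl(\sum_{j\le l}\alpha_j\Bigr)^{1/2}\Bigr\|\le B\quad\text{for all }l.
\]
Then, for all $c_j\in\Cbb^d$,
\[
\sum_k\Bigl|\sum_{j\le k}\alpha_jc_j\Bigr|_{\beta_k}^2\le(6d)^4B^2\sum_j|c_j|_{\alpha_j}^2.
\]
\end{lem}

\begin{proof}
By homogeneity, it suffices to assume $B<1$ and to obtain the constant $(6d)^4$. Define step functions $(\alpha,\beta,c)$ on $[0,2n]$ to be $(\alpha_j,0,c_j)$ on $(2j-2,2j-1)$ and $(0,\beta_j,0)$ on $(2j-1,2j)$. Put
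\[
R(t)=\delta\,\mathrm{Id}+\int_0^t\alpha,\qquad W(t)=\int_t^{2n}\beta,\qquad x(t)=\int_0^t\alpha c.
\]
For small $\delta>0$, the hypothesis gives $W\le R^{-1}$ everywhere. We have to prove that $\int|x|_\beta^2\le(6d)^4\int|c|_\alpha^2$.

The matrices $R_s=(R^{-1}+sW)^{-1}$ satisfy $0\le R_s\le R$ and $\frac{d}{dt}R_s\ge sR_s\beta R_s$. Hence $\int_0^t|R_se|_\beta^2\le|e|_{R(t)}^2/s$ for every $e\in\Cbb^d$. By Lemma~\ref{l_extra},
\[
M(t):=(6d)^{-2}\int_0^tR\beta R\le R(t).
\]
Now put $y_s=(R+sM)^{-1}x$. By \eqref{e_first},
\[
\frac d{dt}\ip{y_s}{x}=2\re\ip{c}{y_s}_\alpha-|y_s|_\alpha^2-\frac{s}{(6d)^2}|Ry_s|_\beta^2\le|c|_\alpha^2-\frac{s}{(6d)^2}|Ry_s|_\beta^2.
\]
The function $\ip{y_s}{x}$ is nonnegative and vanishes at $t=0$. Therefore $\int|Ry_s|_\beta^2\le(6d)^2s^{-1}\int|c|_\alpha^2$. Since $Ry_0=x$, a second application of Lemma~\ref{l_extra} completes the proof.
\end{proof}

\subsection{From intervals to Cauchy kernels}

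\begin{lem}\label{l_int}
Let $f(t)=e/(t-z)$, where $e\in\Cbb^d$ and $z\notin\Rbb$. Then
\[
\|T_\eps f\|_w\lesssim(\cI+d^2\cA)\|f\|_\sigma\quad\text{for all }\eps>0.
\]
The same holds for $T_\eps^*$, with the weights interchanged.
\end{lem}

\begin{proof}
Both sides are continuous in $z$, so we may assume that neither weight has an atom at $\re z$. After a translation, $\re z=0$. For $r>0$, we have
\begin{equation}\label{e_tails}
\sigma((-r,r))\le2rP\sigma(ir),\qquad\int_{|t|\ge r}\frac{d\sigma(t)}{t^2}\le\frac2rP\sigma(ir),
\end{equation}
and similarly for $w$. Let $\Omega_j=\{2^j\le|t|<2^{j+1}\}$ for $j\in\mathbb Z$. We split the kernel $h_\eps(x-t)$, $x\in\Omega_k$, $t\in\Omega_j$, into three parts: $k\ge j+2$, $k\le j-2$ and $|k-j|\le1$.

In the first part $|t|\le|x|/2$, so
\[
h_\eps(x-t)=\frac12\sum_\pm\sum_{n\ge0}\frac{t^n}{(x\pm i\eps)^{n+1}}.
\]
Fix $n$ and a sign, and put
\[
\alpha_j=\int_{\Omega_j}t^{2n}\,d\sigma(t),\qquad\beta_k=\int_{\Omega_{k+2}}|x\pm i\eps|^{-2n-2}\,dw(x).
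\]
Given any $g\in L^2(\sigma)$, let $t^n\one_{\Omega_j}c_j$ be its orthogonal projection onto $t^n\one_{\Omega_j}\Cbb^d$. Then $\int_{\Omega_j}t^n\,d\sigma\,g=\alpha_jc_j$ and $\sum_j|c_j|_{\alpha_j}^2\le\|g\|_\sigma^2$. The corresponding term of the series maps $g$ to a function of squared norm $\sum_k|\sum_{j\le k}\alpha_jc_j|_{\beta_k}^2$.

By \eqref{e_tails} with $r=2^{l+1}$,
\[
\sum_{j\le l}\alpha_j\le2r^{2n+1}P\sigma(ir),\qquad\sum_{k\ge l}\beta_k\le\frac2r(2r)^{-2n}Pw(ir).
\]
So Lemma~\ref{l_Hardy} applies, with $B=2^{1-n}\cA$, to every finite range of indices. Passing to the limit and summing over $n$, we see that the first part has operator norm $\lesssim d^2\cA$. The second part is treated in the same way, by taking adjoints.

For the third part, let $I$ be one of the two components of $\Omega_k$. Let $I'$ be the component of $\Omega_{k-1}\cup\Omega_k\cup\Omega_{k+1}$ that contains $I$. At a point $x\in I$, the third part of $T_\eps f$ equals
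\[
\frac{H_\eps(\sigma\one_{I'}e)(x)}{x-z}+\int_{I'}\frac{(x-t)h_\eps(x-t)}{x-z}\,d\sigma(t)f(t)+\int_{-I'}h_\eps(x-t)\,d\sigma(t)f(t).
\]
We have $|t-z|\le4|x-z|$ for $x\in I$ and $t\in I'$. So the first term, restricted to $I$, has norm at most $4\cI\|\one_{I'}f\|_\sigma$. The kernels of the other two terms are bounded by $2^{-k}$. By \eqref{e_HS} and \eqref{e_tails}, they contribute $\lesssim\sqrt d\,\cA\|\one_{I'\cup(-I')}f\|_\sigma$. It remains to sum the squares over all $I$, using the bounded overlap of the intervals $I'$.
\end{proof}

\subsection{Proof of Theorem~\ref{t_matrix}}

Once more, we multiply the test functions by unimodular factors. Their use below to obtain the $A_2$ condition and to recover the regularizations is known; see \cite{LT1,LT2}.

Let $\omega$ be a Lipschitz function on $\Rbb$ with $|\omega|=1$. The operator $T_\eps-\omega T_\eps\bar\omega$ has kernel $h_\eps(x-t)(1-\omega(x)\overline{\omega(t)})$, which is bounded uniformly in $\eps$. By \eqref{e_HS} and dominated convergence,
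\begin{equation}\label{e_Somega}
T_\eps-\omega T_\eps\bar\omega\longrightarrow S_\omega\quad\text{in norm as }\eps\to0,
\end{equation}
where $S_\omega$ has kernel $(1-\omega(x)\overline{\omega(t)})/(x-t)$.

\subsubsection{Necessity}
Clearly, $\cI\le\cN$. Let $\im z>0$ and $\omega_z(t)=(t-z)/(t-\bar z)$. The kernel of $S_{\omega_z}$ is
\begin{equation}\label{e_rank}
\frac{-2i\im z}{(x-\bar z)(t-z)}.
\end{equation}
Hence $\|S_{\omega_z}\|=2\|Pw(z)^{1/2}P\sigma(z)^{1/2}\|$. By \eqref{e_Somega}, this is at most $2\cN$. So $\cA\le\cN$.

\subsubsection{Sufficiency}
Suppose that $\cA$ and $\cI$ are finite. Let $\mathcal D_1$ be the space of $f\in L^2(\sigma)$ with $\sup_\eps\|T_\eps f\|_w<\infty$, and define $\mathcal D_2\subset L^2(w)$ similarly for $T_\eps^*$. Fix a free ultrafilter on $\mathbb N$. For $f\in\mathcal D_1$ and $g\in\mathcal D_2$, let $Xf$ and $Yg$ be the weak limits of $T_{1/n}f$ and $T_{1/n}^*g$ along it. Then $\ip{Xf}{g}=\ip{f}{Yg}$. The spaces $\mathcal D_j$ are invariant under multiplication by any $\omega$ as above, and
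\begin{equation}\label{e_Xomega}
X-\omega X\bar\omega=S_\omega\quad\text{on }\mathcal D_1.
\end{equation}

In both $L^2(\sigma)$ and $L^2(w)$, let $U$ be multiplication by $\omega_i$, and let $E_j$ consist of the functions $e/(t+i)$, $e\in\Cbb^d$. These subspaces are cyclic by the Stone--Weierstrass theorem. Lemma~\ref{l_int} gives $E_j\subset\mathcal D_j$, and hence $\cP_j\subset\mathcal D_j$. In particular, $X$ and $Y$ are densely defined and closable. By \eqref{e_rank}, the operator $S_{\omega_i}$ vanishes on $E_1^\perp$ and takes values in $E_2$. Thus \eqref{e_comm} holds.

The space $(U-\mu)^{-1}E_j$ consists of the functions $e/(t-z)$ with $z=i(1+\mu)/(1-\mu)$. On these functions, $X$ and $Y$ agree with the closures of their restrictions to $\cP_j$, by closability. So Lemma~\ref{l_int} and Theorem~\ref{t_shift} give $\|X\|\lesssim d\,\cI+d^3\cA$.

By \eqref{e_Xomega}, we have $\|S_\omega\|\le2\|X\|$ for $\omega(t)=\exp(i\xi t)$, $\xi\in\Rbb$. Finally,
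\[
h_\eps(x)=\int_\Rbb\frac{1-\exp(i\xi x)}{x}\cdot\frac\eps2\exp(-\eps|\xi|)\,d\xi.
\]
Thus $T_\eps$ is an average of these operators $S_\omega$, and $\cN\le2\|X\|$. The theorem is proved.

\section{Truncated Toeplitz operators}\label{s_tto}

\subsection{Main definitions and formulation of the result}

The map $\cC f=\Theta\overline{zf}$ is an antilinear isometric involution of $L^2(\T)$ that preserves $K_\Theta$ and $K_\Theta^\infty$. For $\la\in\D$, put
\[
k_\la(z)=\frac{1-\overline{\Theta(\la)}\Theta(z)}{1-\bar\la z},\qquad Q_\la h(z)=\frac{h(z)-h(\la)}{z-\la}.
\]
Then $k_\la$ is the reproducing kernel of $K_\Theta$, its conjugate is $\cC k_\la=Q_\la\Theta$, and $Q_\la K_\Theta\subset K_\Theta$.

For any $f\in K_\Theta$, we write
\[
\|A_\varphi f\|=\sup\Bigl\{\Bigl|\int_\T\varphi f\bar g\,dm\Bigr|:\ g\in K_\Theta^\infty,\ \|g\|\le1\Bigr\}\in[0,\infty].
\]
For bounded $f$, this is the usual norm. Since $A_{\bar\varphi}$ is formally adjoint to $A_\varphi$, the operator $A_\varphi$ is bounded exactly when $A_{\re\varphi}$ and $A_{\im\varphi}$ are. So it is enough to consider real symbols.

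\begin{theorem}\label{t_tto}
Let $\Theta$ be a nonconstant inner function, let $\varphi\in L^2(\T)$ be real, and put $\chi=P_\Theta((1-\Theta)\varphi)$. Let $\cT$ be the best constant in
\begin{equation}\label{e_tto}
\|A_\varphi Q_\la h\|\le\cT\|Q_\la h\|,\qquad\la\in\D,\quad h\in\spn\{\Theta,\chi\}.
\end{equation}
Then $A_\varphi$ is bounded if and only if $\cT<\infty$, and $\cT\le\|A_\varphi\|\le40\,\cT$.
\end{theorem}

\subsection{Proof of Theorem~\ref{t_tto}}

Only the upper bound needs a proof, so suppose that $\cT<\infty$. The operator $A=A_\varphi$, with domain $K_\Theta^\infty$, is symmetric. Let $X=A^*$. Its domain consists of the $f\in K_\Theta$ with $\|A_\varphi f\|<\infty$, and $\|Xf\|=\|A_\varphi f\|$ for such $f$.

\subsubsection{Step 1: the shift}
Put $\gamma=(1-\Theta)/(1-\Theta(0))$. We use Clark's unitary operator $U$ on $K_\Theta$ \cite{Cl}, which is given by
\[
U^{-1}f=\frac{f-f(0)\gamma}{z}.
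\]
Thus $Ug$ is the unique element of $K_\Theta$ of the form $zg+c\gamma$, $c\in\Cbb$. In particular, $U^{\pm1}$ preserve $K_\Theta^\infty$. Since $\Theta\bar\gamma$ is a multiple of $\gamma$, we also have $\cC U^{-1}=U\cC$. Solving the equation $(U-\la)g=f$, we get
\[
(U-\la)^{-1}f=Q_\la f+\frac{f(\la)}{1-\Theta(\la)}Q_\la\Theta,\qquad\la\in\D.
\]
So $(U-\la)^{-1}k_0$ is a nonzero multiple of $Q_\la\Theta=\cC k_\la$, and therefore $\Cbb k_0$ is cyclic. Put $E=\spn\{k_0,\chi\}$. Then \eqref{e_tto} says that $\|Xf\|\le\cT\|f\|$ for $f\in(U-\la)^{-1}E$, $\la\in\D$.

We claim that the same estimate holds for $|\la|>1$. First, $U\cC k_0=UQ_0\Theta$ is a multiple of $k_0$. Next, $\cC\chi=-P_\Theta(\bar z(1-\Theta)\varphi)$. So, for $g\in K_\Theta$ with $g(0)=0$,
\[
\ip{U\cC\chi}{g}=\ip{\cC\chi}{\bar zg}=-\ip{\chi}{g}.
\]
Thus $U\cC\chi+\chi\in\Cbb k_0$, and $U\cC E=E$. It follows that
\[
\cC(U-\la)^{-1}E=(1-\bar\la U)^{-1}U\cC E=(U-1/\bar\la)^{-1}E,\qquad0<|\la|<1.
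\]
Since $\varphi$ is real, $\|A_\varphi\cC f\|=\|A_\varphi f\|$, and the claim follows.

\subsubsection{Step 2: the commutation relation}
For $f,g\in K_\Theta^\infty$, we have
\begin{align*}
\ip{(A-UAU^{-1})f}{g}&=\int_\T\varphi\Bigl(f\bar g-(f-f(0)\gamma)\overline{(g-g(0)\gamma)}\Bigr)dm\\
&=f(0)\ip{\varphi\gamma}{g}+\overline{g(0)}\ip{f}{\varphi\gamma}-f(0)\overline{g(0)}\int_\T\varphi|\gamma|^2\,dm.
\end{align*}
Here $P_\Theta(\varphi\gamma)$ is a multiple of $\chi$. Hence $A=UAU^{-1}+J\pi$, where $\pi$ is the orthogonal projection onto $E$ and $J$ is a self-adjoint operator on $E$. Taking adjoints, we get $X=UXU^{-1}+J\pi$, with equality of domains. The domain of $X$ contains $U^{-1}E$. It therefore contains $\cP=\spn\{U^nE:n\in\mathbb Z\}$.

\subsubsection{Step 3: symmetry}
The function $\chi$ may be unbounded, so we must check that $X$ is symmetric on $\cP$. On the domain of $X$, consider the form
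\[
\Gamma(f,g)=\ip{Xf}{g}-\ip{f}{Xg}.
\]
It is continuous in the graph norm, and it vanishes if $f$ or $g$ lies in $K_\Theta^\infty$. By Step~2, $\Gamma(Uf,Ug)=\Gamma(f,g)$. Take $f=(U-\la)^{-1}(\chi+ck_0)$, where $\la\in\D$ and $c\in\Cbb$. Expanding $f$ in its Neumann series, we obtain
\[
(1-|\la|^2)\Gamma(f,f)=\sum_{N\ge0}\la^N\Gamma(U^{-N}\chi,\chi)+\sum_{N\ge1}\bar\la^N\Gamma(U^N\chi,\chi)=:Z(\la).
\]
The function $Z$ is harmonic and does not depend on $c$. By Step~1 and \eqref{e_norm},
\[
|Z(\la)|\le2\cT\min_{c\in\Cbb}\|\chi+ck_0\|_\la^2.
\]
Apply \eqref{e_pot} to the cyclic subspace $\Cbb k_0$. It shows that the means of $|Z|$ over the circles $|\la|=r$ tend to zero as $r\to1$. So $Z=0$, and $\Gamma$ vanishes on $\cP\times\cP$.

Theorem~\ref{t_shift} now applies with $E_1=E_2=E$, $Y=X$ and $d=2$. It gives $\|Xf\|\le40\,\cT\|f\|$ on $\cP$. Since $X$ is closed and $\cP$ is dense, this holds on all of $K_\Theta$. As $X$ extends $A$, the theorem is proved.

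\subsection{The reproducing kernel thesis}

We now show that it is not enough to take $h=\Theta$ in \eqref{e_tto}. We use the following result from \cite{NV}, which is also discussed in \cite{BCFMT}.

\begin{theorem*}
(F.~Nazarov, A.~Volberg.) There exist an inner function $\Theta$ and a nonnegative function $\varphi\in L^2(\T)$ such that $\int_\T|k_\la|^2\varphi\,dm\le\|k_\la\|^2$ for all $\la\in\D$, but $K_\Theta$ does not embed boundedly into $L^2(\varphi\,dm)$.
\end{theorem*}

This example controls only $\ip{A_\varphi k_\la}{k_\la}$, whereas the question in \cite{BCFMT} concerns $\|A_\varphi k_\la\|$. A change of the symbol closes the gap.

\begin{theorem}\label{t_rkt}
There exist an inner function $\Theta$ and a nonnegative function $\psi\in L^2(\T)$ such that $A_\psi$ is unbounded, although
\[
\|A_\psi k_\la\|\le\|k_\la\|\quad\text{and}\quad\|A_\psi\cC k_\la\|\le\|\cC k_\la\|\quad\text{for all }\la\in\D.
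\]
\end{theorem}

\begin{proof}
Take $\Theta$ and $\varphi$ as above, and put $\varphi_n=\min(\varphi,n)$. The operators $A_{\varphi_n}$ are bounded and positive. By monotone convergence, $B_n:=\|A_{\varphi_n}\|\to\infty$. Let $k$ be $k_\la$ or $\cC k_\la$; these two functions have the same modulus on $\T$. By positivity,
\[
\|A_{\varphi_n}k\|^2\le B_n\ip{A_{\varphi_n}k}{k}\le B_n\|k\|^2.
\]
Choose $n_j$ with $B_{n_j}\ge16^j$, and put
\[
\psi=\sum_{j\ge1}2^{-j}B_{n_j}^{-1/2}\varphi_{n_j}.
\]
The series converges in $L^2(\T)$ and $k$ is bounded, so $\|A_\psi k\|\le\|k\|$. On the other hand, all the terms are nonnegative. Hence $\|A_\psi\|\ge2^{-j}B_{n_j}^{1/2}\ge2^j$ for every $j$.
\end{proof}

\section{Concluding remarks and open problems}\label{s_remarks}

\subsection{Matrix weights}

The hypothesis on point masses in Theorem~\ref{t_matrix} is the matrix form of the one in \cite{LSSU,La}. Without it, the limit in \eqref{e_Somega} acquires a diagonal term, which may have infinite rank. Our argument therefore does not give a matrix version of the more general theorem in \cite{Hy}.

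\begin{problem}
Does the theorem of \cite{Hy} on measures with common point masses extend to matrix weights?
\end{problem}

The dimension enters the proof of Theorem~\ref{t_shift} only through Lemma~\ref{l_extra}. We do not know whether the resulting powers of $d$ are optimal.

\begin{problem}
What is the best possible dependence on $d$ in Theorems~\ref{t_shift} and~\ref{t_matrix}?
\end{problem}

\subsection{Model spaces}

The reproducing kernels and their conjugates do suffice for some inner functions, such as $\Theta=\exp\frac{z+1}{z-1}$; see \cite{BCFMT}. In view of Theorem~\ref{t_rkt}, this leaves the following question.

\begin{problem}
For which inner functions $\Theta$ is it enough to take $h=\Theta$ in \eqref{e_tto}?
\end{problem}

\end{document}
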